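# Ornstein's Factor Theorem on Trees with Shared Randomness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over an amenable group, every factor of an IID process is isomorphic to an IID process. We prove a version of this theorem for free groups in which the isomorphism may consult, but not alter, a fixed independent source of invariant randomness. A finite-valued process is isomorphic to an IID process in this sense if and only if it can be coded from IID labels and that source without creating entropy. This holds for every finite-valued direct factor of a Bernoulli shift, and Bowen's $f$-invariant classifies all such processes. The main tool is a sampling theorem that replaces the Rokhlin lemma. Its proof uses the entropy-increasing map of Ornstein and Weiss.

## 1. Introduction

Let $\Gamma$ be the free group on a set $\mathsf S$ of $r\ge2$ generators. We identify $\Gamma$ with the vertices of the $2r$-regular tree whose edges are $[v,vs]$ for $s\in\mathsf S$. Write $o$ for the identity and $B_n$ for the ball of radius $n$ about $o$. A **field** is a family of random variables indexed by $\Gamma$, and a **process** is a field with values in a finite set. Fields that occur together are assumed to have a joint law that is invariant under left translation. A **factor** of a field is its image under an equivariant measurable map. Two fields are **isomorphic** if they can be coupled so that each is a factor of the other. Logarithms are to base 2.

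Ornstein (1970) proved that over $\mathbb Z$, factors of IID processes are isomorphic to IID processes. Ornstein and Weiss (1987) extended this to amenable groups. They also observed that on a free group, the map
$$(x_v)_v\mapsto\big((x_v+x_{vs})_{s\in\mathsf S}\big)_v \pmod 2 \tag{1.1}$$
turns one fair bit per vertex into $r$ fair bits per vertex. Nevertheless, Bowen (2010a) found an isomorphism invariant $f$ for processes on free groups that equals the base entropy for IID processes. Seward (2019, 2020) has since proved the theorems of Krieger and Sinai for all countable groups.

Other parts of the classical theory fail without amenability. These include the factor theorem for some groups (Popa 2006), the inverse-limit theorem (Bowen 2016), and the weak Pinsker theorem (Bowen 2018). Lyons (2017) put forward the extension of Ornstein theory as a reason to study factors of IID on trees, and recorded Bowen's question whether they are all isomorphic to IID processes. We know of no general isomorphism theorem in this setting, even for direct factors.

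We obtain one by letting the two processes share some randomness. A **clock** of length $L\ge3$ is the field $\Theta$ with values in $\mathbb R/L\mathbb Z$ for which $\Theta_o$ is uniform and the increments along edges are independent and uniform on $[-1,1]$. Let $Z^1$ consist of independent clocks, one of each integer length $L\geq 3$, together with an independent IID uniform $[0,1]$ field. Let $Z=(Z^1,Z^2,\dots)$ be a sequence of independent copies of $Z^1$. This field is mixing.

Call $X$ and $Y$ **$Z$-isomorphic** if they can be coupled with $Z$ so that each of $X,Y$ is independent of $Z$, and each is a factor of the other together with $Z$. Equivalently, there is an isomorphism $X\times Z\cong Y\times Z$ that is the identity on $Z$. Thus the coding rule is random, and its law is invariant.

This notion retains the classical distinctions. It preserves $f$, by (2.1) below, so the 2-shift and the 4-shift remain distinct. The free Ising measure beyond the reconstruction threshold is not $Z$-isomorphic to an IID process; see Section 7.

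To state our theorem, we need to say when a coding creates entropy. A **description** of a process $\eta$ over a field $E$ is a list of processes $\alpha^1,\dots,\alpha^m$ with $\alpha^m=\eta$. Its **cost** is
$$\sum_{i=1}^m H(\alpha^i_o\mid \alpha^1,\dots,\alpha^{i-1},E).$$
Conditioning on a field without a subscript always means conditioning on all its values. Let $U$ be independent of $Z$ and assign an infinite sequence of fair bits independently to each vertex. For processes $\xi,\eta$ that are factors of $(U,Z)$, let $h(\eta\mid\xi)$ be the infimum of the costs of descriptions of $\eta$ over $(\xi,Z)$ by factors of $(U,Z)$. Write $h(\eta)$ when $\xi$ is constant. This is a form of Seward's outer Rokhlin entropy, taken relative to $Z$.

Let the process $X$ be a factor of $(U,Z)$ that is independent of $Z$. We shall see that $h(X)\le f(X)$. Call $X$ **non-inflating** if $h(X)=f(X)$. The output of (1.1) is inflating, since it has $h\le1$ and $f=r$.

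**Theorem 1.1.** *A process is $Z$-isomorphic to an IID process if and only if it has the law of a non-inflating factor. Two such processes are $Z$-isomorphic if and only if they have the same $f$-invariant.*

Here are two sufficient conditions that make no reference to $Z$.

**Corollary 1.2.** *A process $X$ is $Z$-isomorphic to every IID process of entropy $f(X)$ in each of the following cases.*

*(a) $X$ is a direct factor of a Bernoulli shift. That is, for some field $X'$ independent of $X$, the pair $(X,X')$ is isomorphic to an IID field, of finite or infinite entropy.*

*(b) $X$ is a factor of an IID process $W$, and $f(X)+h^{\rm Rok}(W\mid X)=H(W_o)$.*

Here $h^{\rm Rok}(W\mid X)$ is the relative Rokhlin entropy: the infimum of $H(\alpha_o\mid X)$ over countable-valued factors $\alpha$ of $W$ that, together with $X$, determine $W$. Over an amenable group, the identity in (b) holds for every factor, by the Abramov–Rokhlin formula. So (b) is Ornstein's factor theorem, with that formula as its hypothesis. We do not remove $Z$, and we do not treat inflating factors, so we do not answer Bowen's question in its original form.

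Let $h_{\rm in}(\eta\mid E)$ be the infimum of the costs of descriptions of $\eta$ over $E$ by factors of $(\eta,E)$. The following result replaces the Rokhlin lemma. Its error bound does not depend on the alphabet of $\eta$.

**Theorem 1.3.** *Let $E$ be a field and $\eta$ a process with $h_{\rm in}(\eta\mid E)<f(\eta\mid E)+\gamma$. Let $Z'$ be a copy of $Z$ independent of $E$. For every $n$, there is a factor $\eta'$ of $(E,Z')$ such that the laws of $(E,\eta'_{B_n})$ and $(E,\eta_{B_n})$ are within total variation distance $|B_n|\sqrt{2r\gamma}$.*

Several ideas in the proofs come from elsewhere. Computing entropy along an invariant random order goes back to Kieffer (1975); for trees, see Austin and Podder (2018). Section 3 is modeled on the area theorem and threshold saturation for spatially coupled codes (Méasson, Montanari and Urbanke 2008; Kudekar, Richardson and Urbanke 2011). Section 4 uses the coupling method of Marton (1986). The relation between Bethe entropy and finite covers in Section 5 is familiar from Vontobel (2013). Section 6 uses the hashing of Slepian and Wolf (1973) and the backward decoding of network information theory. The final category argument is that of Burton and Rothstein; see Burton, Keane and Serafin (2000). Bowen showed that it fails on the space of all joinings (see Seward 2020), and we apply it to a smaller space.

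## 2. The $f$-Invariant and Local Descriptions

For a process $\xi$ and a field $E$, put $\xi^{(n)}_v:=(\xi_{vx})_{x\in B_n}$ and
$$F(\xi\mid E):=(1-2r)H(\xi_o\mid E)+\sum_{s\in\mathsf S}H(\xi_o,\xi_s\mid E),\qquad f(\xi\mid E):=\inf_nF(\xi^{(n)}\mid E).$$
Bowen (2010a,b) showed that $F$ does not increase when one adjoins to each value a function of the value at the neighbor in a fixed direction. The proof uses only submodularity of entropy, so it holds conditionally on $E$. Hence $F\big((\xi^{(n)},\eta^{(m)})\mid E\big)$ decreases in $n$ and in $m$. Letting $n\to\infty$ and then $m\to\infty$ gives Bowen's addition formula,
$$f(\xi,\eta\mid E)=f(\xi\mid E)+f(\eta\mid\xi,E).\tag{2.1}$$

Since $B_n$ is a tree,
$$|B_n|-\sum_{s\in\mathsf S}|B_n\cap sB_n|=1.\tag{2.2}$$
We have $f(\xi\mid E)\le H(\xi_o\mid E)$. By (2.2), equality holds when the values of $\xi$ are conditionally independent given $E$. Applying (2.1) to a description gives
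$$f(\eta\mid E)\le h_{\rm in}(\eta\mid E).\tag{2.3}$$
Submodularity applied to $F(\xi^{(n)}\mid E)$ also gives
$$f(\xi\mid E)\le H(\xi_{B_n}\mid E)-\sum_{s\in\mathsf S}H(\xi_{B_n\cap sB_n}\mid E).\tag{2.4}$$

Write $d(\xi,\eta):=\mathbf P[\xi_o\ne\eta_o]$. Descriptions can be concatenated, so
$$h(\eta,\zeta\mid\xi)\le h(\eta\mid\xi)+h(\zeta\mid\xi,\eta).$$
Also $h(\eta\mid\xi)\le H(\eta_o\mid\xi_o)$. Thus, for fixed alphabets, $h$ is $d$-continuous in both arguments. The function $f(\,\cdot\mid E)$ is upper semicontinuous for $d$.

For a fixed alphabet, give the laws of pairs $(\xi,Z)$ the topology generated by the functions $\mathbf P[\xi_{B_n}=a,\ Z\in A]$. The law of $Z$ is fixed, so this space is compact and metrizable, and it suffices to use events $A$ that involve finitely many $Z^j$. The function $H(\eta_o\mid\xi_K,Z)$ is upper semicontinuous in the joint law for every $K\subseteq\Gamma$, being an infimum of continuous functions.

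A **block factor** of a process $S$ over $E$, of radius $R$, is a process that is a factor of $(S,E)$ and whose value at $v$ depends on $S$ only through $S_{vB_R}$. When $E=Z$, we require in addition that only finitely many $Z^j$ be used. Block factors are $d$-dense among factors.

**Lemma 2.1.** *Let $\xi,\eta$ be block factors of $S$ over $Z$. Suppose that $\eta$ has a description over $(\xi,Z)$ of cost less than $c$ by factors of $(S,Z)$. Then it has a **local** one: its terms are block factors of $S$, and its cost is less than $c$ even if $\xi$ and the earlier terms are observed only in a fixed ball. The same block rules give cost less than $c$ for every $\widetilde S$ such that the law of $(\widetilde S,Z)$ is close enough to that of $(S,Z)$.*

*Proof.* Choose the ball by martingale convergence. The resulting conditional entropies are $d$-continuous, so we may approximate the terms by block factors. The last claim follows from upper semicontinuity. ∎

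## 3. Entropy Along a Random Walk

A **source** over $E$ is a process $S$ whose values are conditionally independent given $E$. Let $T:\Gamma\to\mathbb R$ be independent of $(E,S)$, with $T_o=0$ and with independent increments uniform on $[-1,1]$. Only the increments of $T$ have an invariant law. In Lemmas 3.1 and 3.2 and in Section 4, conditioning on $(E,T)$ is understood. Put
$$H^*(\,\cdot\mid\mathscr G):=\lim_{n\to\infty}H(\,\cdot\mid\mathscr G,S_{\Gamma\setminus B_n}).$$
This limit does not depend on the center of the balls.

**Lemma 3.1.** *Let $\xi^1,\dots,\xi^m$ be block factors of a source $S$, one of which is $S$ itself. Let $t_1,\dots,t_m$ be distinct reals. Announce the value $\xi^i_v$ at time $T_v+t_i$, and let $\mathscr F(p)$ be generated by the announcements made strictly before time $p$. Then*
$$\sum_iH\big(\xi^i_o\mid\mathscr F(t_i)\big)=\sum_iH^*\big(\xi^i_o\mid\mathscr F(t_i)\big)=H(S_o).$$
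*In particular, corresponding terms of the two sums are equal.*

*Proof.* We treat $H^*$; the proof for $H$ is the same. Let $R\ge1$ be a common radius, and put $\sigma_v:=S_{vB_R}$. For a neighbor $w$ of $o$, put $\sigma_{ow}:=S_{B_R\cap wB_R}$.

Given $\sigma_{ow}$, the families $(\sigma_v)$ on the two sides of the edge $[o,w]$ are independent. Consequently:

($*$) New information from the $w$-side lowers the conditional entropies of $\sigma_o$ and of $\sigma_{ow}$ by the same amount. That amount can only decrease when more is known on the $o$-side.

The distant values of $S$ in the definition of $H^*$ can be divided between the two sides, so ($*$) holds for $H^*$.

Let $G_w(p,q)$ be the $H^*$-entropy of $\sigma_{ow}$ given the $o$-side announcements before $p$ and the $w$-side announcements before $q$. For $\delta>0$, put
$$I_w:=\int\big[G_w(p,p)-G_w(p,p+\delta)\big]\,dp,$$
$$J_w:=\int\big[G_w(p,p)-G_w(p+\delta,p)-G_w(p,p+\delta)+G_w(p+\delta,p+\delta)\big]\,dp.$$

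We claim that $0\le J_w\le\delta^2H(\sigma_o)$. Conditioning on $T_w=u$ gives
$$G_w(p,q)=\tfrac12\int_{-1}^1\Psi(p,q-u)\,du,$$
where $\Psi$ is defined like $G_w$ but with $T_w=0$. By ($*$), the mixed differences of $\Psi$ are nonnegative. So $J_w$ is at most the integral of the mixed difference of $\Psi$ over the whole plane. Telescoping in each variable bounds that integral by $\delta^2\sup\Psi$. This proves the claim.

Now $G_s(p,p)$ decreases from $H(\sigma_{os})$ to $0$ as $p$ increases. Moving the root from $o$ to $s$ shifts all times by $T_s$, which does not affect an integral over $p$. Therefore
$$\delta H(\sigma_{os})=\int\big[G_s(p,p)-G_s(p+\delta,p+\delta)\big]dp=I_s+I_{s^{-1}}-J_s.\tag{3.1}$$
Similarly,
$$\delta H(\sigma_o)=\int\big[H^*(\sigma_o\mid\mathscr F(p))-H^*(\sigma_o\mid\mathscr F(p+\delta))\big]dp.$$

Pass from $\mathscr F(p)$ to $\mathscr F(p+\delta)$ by adding, in some order, the new announcements at $o$ and those in each of the $2r$ branches. By ($*$), branch $w$ contributes between $I_w-J_w$ and $I_w$ to the last integral. Subtract (3.1) for each $s\in\mathsf S$ and use (2.2). We find that the announcements at $o$ contribute $\delta H(S_o)+O(\delta^2)$, whatever the order.

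Take $\delta$ smaller than the gaps between the $t_i$. If the announcements at $o$ are added first, their contribution is at least $\delta\sum_iH^*(\xi^i_o\mid\mathscr F(t_i))$. If they are added last, it is at most this quantity. Divide by $\delta$ and let $\delta\to0$. ∎

Write $\eta_{T<a}$ for the restriction of $\eta$ to $\{v:T_v<a\}$. For block factors $\xi,\eta$ of $S$, define the increasing limit
$$b(\eta\mid\xi):=\lim_{\ell\to\infty}H(\eta_o\mid\xi,\eta_{T<0},S_{T<-\ell}).$$

We shall imitate $T$ by a long clock $\Theta$, with values represented in $[0,L)$. Delete the edges along which $\Theta$ passes through $0$, and call the remaining components **slabs**. Given a radius $R$, the **seam** is the set of $v$ with $\Theta_v\notin(R,L-R)$. If $v$ is not in the seam, then $vB_R$ lies in the slab of $v$. Non-seam vertices in different slabs are more than $2R$ apart. Let $T$ have the increments of $\Theta$. Then $\Theta_v=\Theta_o+T_v$ on the slab of $o$, and $\Theta_o$ is independent of $T$.

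**Lemma 3.2.** *Let $\xi,\eta$ be block factors of a source $S$ over $E$.*

*(a) $b(\xi)+b(\eta\mid\xi)+b(S\mid\xi,\eta)\le H(S_o)$.*

*(b) $H^*(\eta_o\mid\xi_{T<\ell},\eta_{T<0})\ge b(\eta\mid\xi)$ for every $\ell>0$.*

*(c) Let $Z'$ be a copy of $Z$ independent of $(E,S)$. For every $\epsilon>0$, $\eta$ has a description over $(\xi,E,Z')$, by factors of $(S,E,Z')$, of cost less than $b(\eta\mid\xi)+\epsilon$.*

*Proof.* Apply Lemma 3.1 to $\xi,\eta,S$ with times $-\ell,0,\ell'$. The three terms are at least
$$H(\xi_o\mid\xi_{T<0},S_{T<R-\ell}),\qquad H(\eta_o\mid\xi,\eta_{T<0},S_{T<-\ell'}),\qquad b(S\mid\xi,\eta),$$
respectively. Letting $\ell,\ell'\to\infty$ gives (a). The middle term equals its starred version, which is at most the left side of (b). Letting $\ell'\to\infty$ gives (b).

For (c), take a clock of length $L$ from $Z'$. List first $S$ restricted to the seam. Then list $\eta$ restricted to $\{j\delta\le\Theta<(j+1)\delta\}$ for $j=0,1,\dots$, and finally $\eta$. The event that $o$ is in the seam contributes $O(1/L)$ to the cost.

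Suppose that $o$ is not in the seam, and let $K$ be the non-seam part of its slab. A ball of radius $R$ that meets $K$ lies in the union of $K$ and the seam. Hence, once $S$ is known on the seam, revealing $S$ everywhere off $K$ does not change the conditional law of $\eta_o$ at the time it is listed. After this revelation we know $\xi$, $\eta_{T<-\delta}$ and $S_{T<-L}$. The cost is therefore at most
$$O(1/L)+H(\eta_o\mid\xi,\eta_{T<-\delta},S_{T<-L}).$$
Take $L$ large and then $\delta$ small. ∎

Let $U^{[N]}$ be the process formed by the first $N$ bits of $U$.

**Proposition 3.3.** *(a) If $\xi,\eta$ are block factors of $S=U^{[N]}$ over $Z$, then $h(\eta\mid\xi)=b(\eta\mid\xi)$, and descriptions by factors of $(S,Z)$ suffice to compute it.*

*(b) For all processes $\xi,\eta$ that are factors of $(U,Z)$, we have $h(\xi,\eta)=h(\xi)+h(\eta\mid\xi)$. These entropies are unchanged if further IID bits are adjoined to $U$.*

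*(c) If the process $X$ is a factor of $(U,Z)$ independent of $Z$, then as $N\to\infty$,*
$$N-f(X)\le f(U^{[N]}\mid X,Z)\le h_{\rm in}(U^{[N]}\mid X,Z)\le N-h(X)+o(1).$$
*In particular, $h(X)\le f(X)$.*

*Proof.* Conditioning on the remaining bits of $U$ and using (2.3) shows that $h(S)=N$. Let $E$ consist of the $Z^j$ used by $\xi$ and $\eta$, and let $Z'$ consist of the others. By subadditivity and Lemma 3.2,
$$N\le h(\xi)+h(\eta\mid\xi)+h(S\mid\xi,\eta)\le b(\xi)+b(\eta\mid\xi)+b(S\mid\xi,\eta)\le N,$$
where the middle inequality holds term by term. This proves (a). The same argument gives $h(\xi,\eta)+h(S\mid\xi,\eta)=N$. Thus (b) holds for block factors, and in general by continuity.

If $\xi$ is a block factor of $U^{[M]}$ with $M\ge N$, then (2.1) gives
$$f(\xi\mid S,Z)=M-N-f(U^{[M]}\mid\xi,S,Z)\ge0.$$
By upper semicontinuity, $f(X\mid S,Z)\ge0$; this includes the case $N=0$. The first inequality of (c) now follows from (2.1). The second is (2.3).

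For the third, choose block factors $\xi_N$ of $U^{[N]}$ with $d(\xi_N,X)\to0$. List $\xi_N$, at cost $o(1)$. Then describe $U^{[N]}$ over $(\xi_N,Z)$, using (a), at cost $N-h(\xi_N)+o(1)$. ∎

## 4. Steering a Block Factor

We next resample a source so that one block factor moves close to a prescribed target while another hardly changes.

Let $A$ be either a cube $\{0,1\}^n$ or the set $\mathrm{Sym}_k^{\,r}$ of $r$-tuples of permutations, regarded as words of length $n=rk$. Let $\rho$ be Hamming distance. Every law $\nu$ on $A$ can be coupled with the uniform law so that
$$\mathbf E\rho\le\sqrt{2n\big(\log|A|-H(\nu)\big)}.\tag{4.1}$$
Indeed, let $\nu_i$ follow $\nu$ for the first $i$ letters and be conditionally uniform thereafter. Changing letter $i$ costs at most $2$, by a transposition. So $\nu_{i-1}$ and $\nu_i$ can be coupled at expected distance at most twice the mean total variation distance between their conditional laws for letter $i$. Sum over $i$, and use Pinsker's inequality, Cauchy–Schwarz and the chain rule.

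**Lemma 4.1.** *Let $\xi,\beta$ be block factors of a source $S$ over $E$. Suppose that $\beta_v\in A_v$, where the sets $A_v$ are as above, are determined equivariantly by $E$, and have bounded word lengths $n_v$. Put $\Delta:=\mathbf E\log|A_o|-b(\beta\mid\xi)$. Given $(E,S)$, let the $\tau_v$ be independent and uniform on $A_v$. Let $V$ be an IID uniform $[0,1]$ field and $\Theta$ a clock, both independent of everything else.*

*For every $\epsilon>0$, if the clock is long enough, there is an invertible equivariant map $(S,\tau,V)\mapsto(S',V')$, depending on $(E,\Theta)$, such that $(E,\Theta,S',V')$ has the law of $(E,\Theta,S,V)$ and*
$$d\big(\xi(S'),\xi(S)\big)<\epsilon,\qquad \mathbf E\rho\big(\beta(S')_o,\tau_o\big)<\sqrt{2\Delta\,\mathbf En_o}+\epsilon.$$

*Proof.* Let $R$ be a common radius, and fix a small $\epsilon'>0$. Take $L$ so large that the seam has density less than $\epsilon'$. By Lemma 3.2(b), there is $t\ge R$ with
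$$H(\beta_o\mid S_{\Gamma\setminus B_t},\xi_{T<L},\beta_{T<0})>b(\beta\mid\xi)-\epsilon'.\tag{4.2}$$
Divide $[0,L)$ into finitely many intervals. Call $v$ **active** if it is not in the seam and no other vertex within distance $2(t+R)$ has its clock value in the same interval. With short enough intervals, $o$ is active with probability more than $1-2\epsilon'$.

Treat the intervals in increasing order. At each stage, the **protected** values are $\xi_u$ for $u$ outside the seam, and $\beta_u$ for active $u$ from earlier stages. For an active $v$ of the current stage, consider the conditional law of $S_{vB_t}$ given $E$, $\Theta$, the source off $vB_t$, and the protected values. Let $\nu$ be the law it induces on $\beta_v$. Using $V_v$, draw a value from $\nu$ that is coupled with $\tau_v$ as in (4.1). Then redraw $S_{vB_t}$ from its conditional law given this value of $\beta_v$.

The variable $\tau_v$ is uniform and has not been used before, so this step preserves the law of $S$ given $(E,\Theta)$. No ball of radius $R$ meets two of the balls resampled at one stage. These balls are therefore conditionally independent and can be resampled simultaneously. Protected values never change, which gives the bound for $\xi$.

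Given $(E,\Theta)$, the sources in different slabs are independent, and each protected value depends on one slab only. In computing $\nu$ at $o$, we may thus ignore protected values in other slabs. Those in the slab of $o$ are among $\xi_{T<L}$ and $\beta_{T<0}$. By (4.2),
$$\mathbf E\big[\log|A_o|-H(\nu);\ o\text{ active}\big]\le\Delta+\epsilon'.$$
The bound for $\beta$ follows from (4.1) and Cauchy–Schwarz.

It remains to make the map invertible. Given the configuration just after the step at $v$, the triple consisting of the old $S_{vB_t}$, $\tau_v$ and $V_v$ has a non-atomic law. Encode it bijectively as a uniform variable $V'_v$. At inactive $v$, encode $(\tau_v,V_v)$ in the same way. The $V'_v$ are then IID and independent of $(E,\Theta,S')$, and the finitely many stages can be undone in reverse order. ∎

## 5. Sampling an Extension

It is easy to sample, independently at each vertex, a local pattern with the correct conditional law. The difficulty is to make neighboring patterns agree. We sample $k$ patterns at each vertex and match them across each edge, which defines a $k$-fold cover of the tree. We then steer the matchings toward the permutation version of (1.1). That target is IID, yet it comes with a labeling of the sheets of the cover.

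*Proof of Theorem 1.3.* Choose a description $\zeta=(\alpha^1,\dots,\alpha^m)$ of $\eta$ by factors of $(\eta,E)$, and choose $t\ge\max(n,1)$, so that
$$c:=\sum_jH(\alpha^j_o\mid\alpha^1_{B_t},\dots,\alpha^{j-1}_{B_t},E)<f(\eta\mid E)+\gamma.$$
By (2.1), $f(\zeta\mid E)=f(\eta\mid E)$. These choices stay fixed as $k\to\infty$.

*The cover.* Given $E$, let $\sigma_{v,1},\dots,\sigma_{v,k}$ be samples from the conditional law of $\zeta_{vB_t}$. Let $u_{v,s}$ be uniform on $\mathrm{Sym}_k$ for $s\in\mathsf S$. Take all of these conditionally independent. They form a source $S$ with
$$H(S_o\mid E)=kH(\zeta_{B_t}\mid E)+r\log k!.$$

For an edge $[v,vs]$, say that $i$ **fits** $j$ if $\sigma_{v,i}$ and $\sigma_{vs,j}$ agree on $vB_t\cap vsB_t$. Choose, by a fixed rule, a permutation $\pi^0$ that maximizes the number of $i$ fitting $\pi^0(i)$. The two samples have the same conditional law on the overlap, so the expected number of misfits is $O(\sqrt k)$.

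Let $Q$ be the group of permutations of the indices at $v$ that preserve the patterns on the overlap. Write $u_{v,s}=qa$, where $q\in Q$ and $a$ belongs to a fixed set of coset representatives. Put $\pi_{v,s}:=\pi^0q$. This is again a maximizer, and $\pi$ is a block factor of $S$.

Given $\sigma$ and $\pi$, only $a$ is needed to recover $u_{v,s}$. Now $\log(k!/|Q|)$ is at most $k$ times the empirical entropy of the overlap patterns. By concavity,
$$H(u_{o,s}\mid\sigma,\pi,E)\le kH(\zeta_{B_t\cap sB_t}\mid E).\tag{5.1}$$

*The entropy of the matchings.* The permutations $\pi$ define a cover of the tree with vertices $(v,i)$. Call $(v,i)$ bad if a misfit edge of the cover lies within distance $t$ of it. If $(v,i)$ is not bad, then $\sigma_{v,i}$ can be read from the central letters of the patterns in its $t$-ball in the cover. The expected number of bad indices at $o$ is $O(\sqrt k)$.

Describe $\sigma$ over $(\pi,E)$ as follows. First list the bad indices and their patterns, at cost $o(k)$. Then, for $j=1,\dots,m$, list the $\alpha^j$-coordinates of all the central letters. Before step $j$, the coordinates $\alpha^1,\dots,\alpha^{j-1}$ of every entire pattern are known. Each pattern has exactly the conditional law of $\zeta$ on its ball. By subadditivity over the $k$ indices, these $m$ steps cost at most $kc$. They determine $\sigma$.

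We can thus describe $S$ by describing $\pi$ as in Lemma 3.2(c), then $\sigma$, and then $u$. By (2.3) and (5.1),
$$kH(\zeta_{B_t}\mid E)+r\log k!\le b(\pi)+kc+o(k)+k\sum_{s\in\mathsf S}H(\zeta_{B_t\cap sB_t}\mid E).$$
By (2.4), therefore,
$$\Delta:=r\log k!-b(\pi)\le k\big(c-f(\eta\mid E)\big)+o(k).\tag{5.2}$$

*Choosing a sheet.* Let $g$ be an independent IID uniform $\mathrm{Sym}_k$-valued process, and put $\tau_{v,s}:=g_{vs}g_v^{-1}$. Since the Cayley graph is a tree, the $\tau_{v,s}$ are independent and uniform. Moreover, each single $g_v$ is independent of $\tau$.

Apply Lemma 4.1 with $\beta=\pi$, this target $\tau$, and constant $\xi$. We get a source $S'$ with the same conditional law as $S$. Denote its patterns and matchings by $\sigma'$ and $\pi'$. Then
$$\mathbf E\rho(\pi'_o,\tau_o)\le\sqrt{2rk\Delta}+1.$$

At each $v$, select the pattern $\sigma'_{v,g_v(1)}$. The index $g_v(1)$ is uniform and independent of $(E,S',\tau)$. So the selected pattern has the conditional law of $\zeta_{vB_t}$ given $E$. Also, $\tau_{v,s}$ sends $g_v(1)$ to $g_{vs}(1)$. Hence the patterns selected at the ends of a given edge disagree with probability at most
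$$\frac{\sqrt{2rk\Delta}+O(\sqrt k)}{k}.$$
By (5.2), this is less than $\sqrt{2r\gamma}$ for large $k$.

Let $\eta'_v$ be the $\eta$-coordinate of the central letter of the pattern selected at $v$. If the selected patterns agree across every edge of $B_n$, then $\eta'_{B_n}$ is read from the pattern selected at $o$. This gives the claimed bound. Apart from $E$, the construction uses only IID labels and one clock, which $Z'$ supplies. ∎

## 6. Copying Without Losing Entropy

Theorem 1.3 reproduces local statistics, but its output may draw its entropy from the auxiliary randomness. We now make the copy carry the information in the base instead.

A **bit field** is a process $\beta$ with $\beta_v\in\{0,1\}^{n_v}$, where $(n_v)$ is a bounded factor of $Z$. Its **rate** is $\mathbf En_o$.

**Lemma 6.1.** *Let $\xi,\eta$ be block factors of $S=U^{[N]}$ over $Z$, and let $\epsilon>0$. Some block factor $\beta$ of $S$ is a bit field of rate less than $h(\eta\mid\xi)+\epsilon$ with $h(\eta\mid\xi,\beta)<\epsilon$.*

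*Proof.* By Proposition 3.3(a) and Lemma 2.1, there is a nearly optimal description $\alpha^1,\dots,\alpha^m$ by block factors. Let $c_i$ be the cost of its $i$th term. Fix $s\in\mathsf S$. By the Rokhlin lemma for $s$ acting on $Z^1$, we can cover all but a small fraction of the vertices by disjoint segments $\{v,vs,\dots,vs^{M-1}\}$, with $M$ large.

The action of $s$ on $(U,Z)$ is ergodic. Fix a small $\delta>0$. By the mean ergodic theorem, on all but a small fraction of the segments, the word $\alpha^i$ has weight at least $2^{-M(c_i+\delta)}$. Here the weight of a word is the product of the conditional probabilities of its letters given $(\alpha^1,\dots,\alpha^{i-1},\xi,Z)$.

At most $2^{M(c_i+\delta)}$ words have such a weight. A random hash to $\lceil M(c_i+2\delta)\rceil$ bits therefore identifies the true word with probability close to $1$, and so does some fixed hash. Let $\beta$ store the $m$ hashes at the first vertex of each segment. By Fano's inequality, the same description has arbitrarily small cost over $(\xi,\beta,Z)$. ∎

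**Proposition 6.2.** *Let $X$ be non-inflating, and let the process $Y$ be a factor of $(U,Z)$ with $h(Y)\le h(X)$. Let $\gamma>0$, and let $\mathscr N$ be an open neighborhood of the law of $(X,Y,Z)$. There is a block factor $\widetilde Y$ of $X$ over $Z$ such that the law of $(X,\widetilde Y,Z)$ lies in $\mathscr N$ and*
$$h_{\rm in}(X\mid\widetilde Y,Z)<h(X)-h(Y)+\gamma.$$

*Proof.* It suffices to construct $\widetilde Y$ and the required description as factors of $X$, $Z$ and an independent copy $Z^+$ of $Z$, with cost measured over $(\widetilde Y,Z,Z^+)$. Indeed, we may then approximate everything by block factors as in Lemma 2.1. Since $X$ is independent of $Z$, unused coordinates of $Z$ can then take the place of $Z^+$.

Let $\epsilon>0$. Below, $o(1)$ denotes quantities that tend to $0$ with $\epsilon$ at a rate depending only on the alphabets of $X$ and $Y$.

*Step 1: writing a message.* Approximate $X,Y$ by block factors $\xi,\eta$ of some $S=U^{[N]}$. Do this so closely that the values of $h$ change by less than $\epsilon$ and that (i) below holds. Lemma 6.1 gives bit fields $\alpha,\beta$ with
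$$\operatorname{rate}\alpha<h(\xi\mid\eta)+\epsilon,\qquad h(\xi\mid\eta,\alpha)<\epsilon,$$
$$\operatorname{rate}\beta<h(\eta\mid\xi)+\epsilon,\qquad h(\eta\mid\xi,\beta)<\epsilon.$$
By Proposition 3.3(b),
$$h(\beta\mid\xi)>\operatorname{rate}\beta-2\epsilon,\qquad h(\beta\mid\xi,\eta)<2\epsilon,$$
and
$$\operatorname{rate}\alpha-\operatorname{rate}\beta<h(X)-h(Y)+4\epsilon.\tag{6.1}$$

Apply Lemma 4.1 to $\xi$ and $\beta$, taking $V$ and $\Theta$ from $Z^+$. Here $\Delta<2\epsilon$. We obtain $S'=\Phi(S,\tau)$, and we use primes for the block factors computed from $S'$. They have the following properties.

1. The law of $(X,\eta',Z)$ lies in $\mathscr N$, and $d(\xi',X)<\epsilon$.
2. $\xi'$ has a local description over $(\eta',\alpha',Z)$ of cost less than $\epsilon$, and $\beta'$ has one over $(\xi',\eta',Z)$ of cost less than $2\epsilon$. The terms of both are block factors of $S'$.
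3. $\mathbf E\rho(\beta'_o,\tau_o)=o(1)$.

We refer to these as (i), (ii) and (iii). They survive if we approximate $\Phi$ by a block map. They then also survive a small change in the law of $(X,S,Z)$, as long as $\tau$ remains conditionally uniform and $(V,\Theta)$ remains independent.

*Step 2: removing $U$.* Since $X$ is non-inflating, Proposition 3.3(c) gives
$$h_{\rm in}(U^{[M]}\mid X,Z)-f(U^{[M]}\mid X,Z)\to0\qquad(M\to\infty).$$
Apply Theorem 1.3 with $E=(X,Z)$, and keep the first $N$ bits of the output. We obtain a factor $S^0$ of $X$, $Z$ and unused coordinates of $Z^+$. The law of $(X,S^0,Z)$ can be made so close to that of $(X,S,Z)$ that (i)–(iii) hold for $\Phi(S^0,\tau)$.

*Step 3: chaining.* Take a new clock from $Z^+$, and divide its circle into $k$ equal arcs. This partitions the vertices into sets $D_1,\dots,D_k$ of density $1/k$. The bit positions of $\alpha$ in $D_j$ have density $(\operatorname{rate}\alpha)/k$. Those of $\beta$ in $D_{j+1}$ have density $(\operatorname{rate}\beta)/k$. By ergodicity and the usual exhaustion argument, there is a matching between these two sets of positions that covers the sparser one and is a factor of $Z$ and the clock.

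Let $P^1,\dots,P^k$ be independent uniform fillings of the bit positions of $\beta$, made from new labels in $Z^+$. Put $\tau^1:=P^1$ and $S^j:=\Phi(S^0,\tau^j)$. Write $\xi^j,\eta^j,\alpha^j,\beta^j$ for the block factors of $S^j$. Define $\tau^{j+1}$ by adding to $P^{j+1}$, modulo 2, the bits of $\alpha^j$ on $D_j$, carried along the matching.

The target $\tau^{j+1}$ is uniform given everything constructed before $P^{j+1}$. Hence each $S^j$ satisfies (i)–(iii), even conditionally on the new clock. Define
$$\widetilde Y_v:=\eta^j_v\qquad(v\in D_j).$$
As the clock length tends to infinity, any fixed ball lies in a single $D_j$ with probability tending to $1$. So for a long clock, the law of $(X,\widetilde Y,Z)$ lies in $\mathscr N$. For the same reason, the descriptions in (ii), restricted to $D_j$, cost less than $\epsilon/k$ and $2\epsilon/k$, even when the conditioning processes are observed only on $D_j$.

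We now describe $X$ over $(\widetilde Y,Z,Z^+)$. List $\xi^k$ on $D_k$, at cost $O(1/k)$. Then, for $j=k-1,\dots,1$, do the following.

- Describe $\beta^{j+1}$ on $D_{j+1}$, at cost at most $2\epsilon/k$.
- List its discrepancies from $\tau^{j+1}$ on $D_{j+1}$. By (iii) and concavity of binary entropy, this costs $o(1)/k$. Subtracting $P^{j+1}$ now reveals the matched bits of $\alpha^j$.
- List the unmatched bits of $\alpha^j$ on $D_j$. By (6.1), this costs at most $(h(X)-h(Y)+4\epsilon)/k$.
- Describe $\xi^j$ on $D_j$, at cost at most $\epsilon/k$.

Finally list $X$, which costs $o(1)$ by (i). The total is at most $h(X)-h(Y)+o(1)+O(1/k)$. Choose $\epsilon$ small, then $k$ large, and then the clock long. ∎

## 7. The Isomorphism Theorem

The next lemma is our form of Ornstein's finitely determined property.

**Lemma 7.1.** *Let $X$ be non-inflating and $\epsilon>0$. There are $\gamma>0$ and a neighborhood $\mathscr N$ of the law of $(X,Z)$ with the following property. Suppose that $\widetilde X$ is a factor of $(U,Z)$, that the law of $(\widetilde X,Z)$ lies in $\mathscr N$, and that $h(\widetilde X)>h(X)-\gamma$. Then, after more IID bits are adjoined to $U$, there is a non-inflating $X'$ with the law of $X$ and with $d(X',\widetilde X)<\epsilon$.*

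*Proof.* Write $X=\phi(U,Z)$. Choose $N$ and a block rule $\xi$ such that $d(\xi(W),X)<\epsilon/3$ for $W:=U^{[N]}$. Choose $\kappa>0$ such that $d(W_1,W_2)<\kappa$ implies $d(\xi(W_1),\xi(W_2))<\epsilon/3$. Choose $\gamma$ with $\sqrt{6N\gamma}<\kappa/2$.

Adjoin a process $B$ of $N$ new fair bits per vertex. By Proposition 3.3(b), $(X,B)$ is non-inflating, with entropy $h(X)+N\ge h(W)$. Proposition 6.2 gives a block rule $\psi$ such that
$$d\big(\xi(\psi(X,B)),X\big)<\epsilon/3,\qquad h_{\rm in}\big(X,B\mid\psi(X,B),Z\big)<h(X)+\gamma.$$
By Lemma 2.1, we can choose $\mathscr N$ so that both inequalities hold with $\widetilde X$ in place of $X$. Then $\widetilde W:=\psi(\widetilde X,B)$ satisfies
$$h(\widetilde W)\ge h(\widetilde X)+N-\big(h(X)+\gamma\big)>N-2\gamma.$$

Choose a block factor $\beta$ of a process $S$, consisting of finitely many of the bits of $(U,B)$, with $d(\beta,\widetilde W)<\kappa/2$ and $h(\beta)>N-3\gamma$. Use Lemma 4.1 for $\beta$, with no second factor to protect and with a clock from an unused coordinate of $Z$. Adjoin a new IID uniform field $V'$, and apply the *inverse* of the map in that lemma to $(S,V')$.

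We obtain independent IID fields $(S^0,\tau,V)$. They are independent of $Z$ and of the bits outside $S$. Together with $Z$, they generate the same $\sigma$-field as $(S,V',Z)$. Moreover, $d(\tau,\beta)<\kappa/2$.

Thus the enlarged system is generated by $Z$ and an independent copy $U'$ of $U$ whose first $N$ bits are $\tau$. Put $X':=\phi(U',Z)$. Since $(X',U',Z)$ has the law of $(X,U,Z)$, the process $X'$ is non-inflating. Finally,
$$d(X',\widetilde X)\le d\big(X',\xi(\tau)\big)+d\big(\xi(\tau),\xi(\widetilde W)\big)+d\big(\xi(\widetilde W),\widetilde X\big)<\epsilon.\qquad∎$$

We also note that direct factors are non-inflating. Suppose that $U$ is generated by a process $X$ and an independent field $X'$. Every description of $X$ by factors of $(U,Z)$ has cost at least
$$h_{\rm in}(X\mid X',Z)\ge f(X\mid X',Z)=f(X).\tag{7.1}$$
So $h(X)=f(X)$. In particular, every IID process has a non-inflating realization.

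*Proof of Theorem 1.1.* Let $X$ and $Y$ be non-inflating, with $f(X)=f(Y)$. Let $\mathscr J_0$ be the set of laws of $(X',Y',Z)$, where $X'$ and $Y'$ are non-inflating factors of $(U,Z)$ with the laws of $X$ and $Y$. Its closure $\mathscr J$ is nonempty, compact and metrizable. Under every law in $\mathscr J$, each of the two processes is independent of $Z$.

For $\delta>0$, the condition
$$H(Y'_o\mid X',Z)<\delta\tag{7.2}$$
defines an open subset of $\mathscr J$. We claim that this subset is dense.

Start with $(X',Y',Z)$ whose law is in $\mathscr J_0$, and fix a small $\epsilon>0$. Take $\gamma$ and $\mathscr N$ from Lemma 7.1 applied to $Y'$. Since $h(X')=h(Y')$, Proposition 6.2 gives a factor $\widetilde Y$ of $(X',Z)$ with $h(X'\mid\widetilde Y)<\gamma$, such that the law of $(X',\widetilde Y,Z)$ is as close as we like to the original one. In particular, we can put the law of $(\widetilde Y,Z)$ in $\mathscr N$. Subadditivity gives $h(\widetilde Y)>h(Y')-\gamma$.

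Lemma 7.1 now gives a non-inflating copy $Y''$ of $Y$ with $d(Y'',\widetilde Y)<\epsilon$. By Proposition 3.3(b), $X'$ remains non-inflating when bits are adjoined. So the law of $(X',Y'',Z)$ belongs to $\mathscr J_0$. For small $\epsilon$, it is close to the original law and satisfies (7.2), by Fano's inequality. This proves the claim.

The same holds with $X$ and $Y$ interchanged. By the Baire category theorem, some law in $\mathscr J$ has
$$H(Y'_o\mid X',Z)=H(X'_o\mid Y',Z)=0.$$
This law is a $Z$-isomorphism. Since $f(X)=h(X)\in[0,\infty)$, we may take $Y$ to be IID.

Conversely, $Z$-isomorphic processes have the same $f$-invariant, by (2.1) with $E=Z$. Suppose that $X$ is $Z$-isomorphic to an IID process $Y$. Realize $Y$ as a non-inflating factor, and compute $X$ from $(Y,Z)$. Then $h(X)=h(Y)=f(Y)=f(X)$, so $X$ is non-inflating. ∎

*Proof of Corollary 1.2.* In case (a), adjoin IID bits to $X'$ so that $(X,X')$ is isomorphic to $U$, and use (7.1).

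In case (b), realize $W$ as a direct factor of $U$. If $\alpha$ determines $W$ given $X$, then a sufficiently fine finite coarsening of $\alpha$, followed by $W$, describes $W$ at cost at most $H(\alpha_o\mid X)+\epsilon$. Hence $h(W\mid X)\le h^{\rm Rok}(W\mid X)$, and
$$h(X)\ge H(W_o)-h^{\rm Rok}(W\mid X)=f(X).$$
In both cases, Theorem 1.1 applies. ∎

We give three examples of direct factors. The first is any process whose Cartesian square is isomorphic to an IID process.

Second, let $X$ take values $\pm1$, and observe $y_v(t):=tX_v+W_v(t)$, where the $W_v$ are independent Brownian motions. The field $y$ is isomorphic to $(X,W)$. Its innovations
$$y_v(t)-\int_0^t\mathbf E\big[X_v\mid y(u'),\,u'\le u\big]\,du$$
form an IID field of Brownian motions. Whenever the innovations determine $y$, therefore, $X$ is a direct factor. Nam, Sly and Zhang (2022) used this equation to code the free Ising measure from IID labels. Corollary 1.2 upgrades every coding of this kind to a $Z$-isomorphism.

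Third, let $a\in\mathbb Z\Gamma$ be invertible in $\ell^1(\Gamma)$, and consider Haar measure on
$$X_a:=\{x\in(\mathbb R/\mathbb Z)^\Gamma:x*a=0\}.$$
This action is expansive, so it has a finite generator. Let $x$ be IID uniform, and let $w\in[0,1)^\Gamma$ represent $x*a$. Then $x\mapsto(x-w*a^{-1},\,w)$ is an isomorphism onto the product of $X_a$ with an IID field. Thus every such action is $Z$-isomorphic to an IID process. See Lind and Schmidt (2022) for an example that is isomorphic to one outright.

In the other direction, the free Ising measure with edge correlation $\theta\ge0$ is a factor of IID exactly when $\theta\le(2r-1)^{-1/2}$. Sufficiency is due to OpenAI (2026), and necessity to Sly; see Theorem 3.1 of Lyons (2017). Shared randomness does not help above this threshold. If a centered process $X$ is a factor of $(U,Z)$ independent of $Z$, then the approximations $\mathbf E[X_v\mid U_{vB_m},Z]$ are uncorrelated at distances greater than $2m$. That is all Sly's argument requires.

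We close with the two questions that separate Theorem 1.1 from the classical factor theorem.

**Question 7.2.** Can $Z$ be dispensed with in Corollary 1.2(a)?

**Question 7.3.** Does every finite-valued factor of IID have a non-inflating realization? The output of (1.1) does, since it is itself IID.
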